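\documentclass[11pt]{amsart}
\usepackage{hyperref}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bE}{\ensuremath{\mathbf{E}}}
\newcommand{\polylog}{\operatorname{polylog}}

\begin{document}

\title[Deterministic parallel maximal matching]{Deterministic parallel maximal matching in linear work and nearly logarithmic time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The usual way to derandomize a parallel symmetry-breaking algorithm is to search a small probability space in each of its $O(\log n)$ rounds. On an EREW PRAM each search takes logarithmic time. For maximal matching this leads to the $O(\log^2 n)$ time bound of Luby (1986), and later research has concentrated on reducing the work.

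We give a deterministic EREW algorithm which finds a maximal matching of a graph with $m$ edges and $n$ vertices in $\log n \cdot (\log \log n)^{O(1)}$ time and $O(m+n)$ work. The work is optimal, and the time is optimal up to the $\log \log n$ factors.

The main tool is a method for rounding a fractional matching with small entries so that only a $2^{-k}$ fraction of its saturated vertices are lost. Its running time, and the total number of random bits it uses on the whole graph, are nearly linear in $k$. One search over its random bits then does the work of many rounds of Luby's algorithm.
\end{abstract}

\maketitle

\section{Introduction}
Suppose that a randomized algorithm proceeds in $O(\log n)$ rounds, each of which removes a constant fraction of the edges of a graph in expectation. The algorithms of Israeli \& Itai \cite{ii} for maximal matching and of Luby \cite{luby-mis} for maximal independent set (MIS) have this form. If a round needs only pairwise independence, we can make it deterministic by searching a small probability space for a good outcome. To compare two outcomes we must count edges over the whole graph, and on an EREW PRAM this takes $\Omega(\log n)$ time. So the method needs $\log^2 n$ time, however efficient the search may be.

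Luby \cite{luby-mis} attained time $O(\log^2 n)$ with polynomially many processors. Subsequent algorithms have lowered the work. Han \cite{han96} obtained time $O(\log^{2.5} n)$ with a linear number of processors. Harris \cite{harris}, building on the binary search of \cite{luby-old}, computed an MIS in $\tilde O(\log^2 n)$ time with $(m+n) n^{o(1)}$ processors. For maximal matching, Kelsen \cite{kelsen} reached $O(m+n)$ work, and Han \cite{han95} did so in $O(\log^3 n)$ time. Recently Ghaffari \& Jiang \cite{gj} and Hutton \& Melrod \cite{hm} obtained linear work and polylogarithmic time for MIS as well. To our knowledge, no published deterministic EREW algorithm for maximal matching in general graphs is faster than $O(\log^2 n)$, for any polynomial processor count. With randomness, Ghaffari \& Haeupler \cite{gh} showed that even an MIS can be found in $O(\log n)$ time and nearly linear work.

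We show that for maximal matching, randomness can be removed at no cost in work and almost none in time.

\begin{theorem}
\label{main-thm}
There is a deterministic EREW PRAM algorithm to find a maximal matching of a graph with $m$ edges and $n$ vertices, using $\log n \cdot (\log \log n)^{O(1)}$ time and $O(m+n)$ work.
\end{theorem}

The same bounds follow for a $2$-approximate minimum vertex cover. We have not tried to optimize the power of $\log \log n$. The proof depends on the flow structure of matchings, and we do not obtain the corresponding result for MIS.

\subsection{Overview of our approach and improvements}
We construct a randomized procedure which reduces the number of edges by a factor $2^K$ in $\tilde O(\log n)$ time, using only $\tilde O(K)$ random bits. All values of these bits can be tried in parallel. Searching for the seeds of several rounds at once is a familiar idea for graphs of low degree \cite{cdp}. The difficulty is that a single round of the known algorithms uses about $\log \Delta$ random bits on a graph of degree $\Delta$.

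Our procedure finds a nearly maximal fractional matching with small entries, and then a matching which covers almost all of its saturated vertices. This outline comes from dynamic matching algorithms \cite{bhi, bksw}. We need both steps to have error $2^{-k}$ at a cost nearly linear in $k$. The classical way to round is by repeated halving along Euler trails \cite{lpv, is, hkp, fischer}, which we review in Section~\ref{halving-sec}. For entries of size $2^{-\Theta(k)}$ it needs $\Theta(k)$ steps on trails of length $2^{\Theta(k)}$, and so it takes $\Theta(k^2)$ time.

In Section~\ref{small-sec}, we round in $\tilde O(k)$ time when all the entries are at least $1/\polylog n$. The Chinese Remainder Theorem splits the problem into independent problems with small denominators. We solve each of them by a recursion which squares the error.

In Section~\ref{large-sec}, which is the core of the paper, we reduce the case of small entries to this one. Sampling gives a subgraph of polylogarithmic degree, but its degrees have relative error $1/\polylog n$, which is far more than $2^{-k}$. We take two independent samples and let the errors of each diffuse along the edges of the other, where they cancel. To ensure that the diffusion spreads quickly, we first map the graph into a hypercube.

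In Section~\ref{frac-sec}, we compute the fractional matching, using expanders and a second recursion which squares the error. In Section~\ref{mm-sec}, we prove Theorem~\ref{main-thm}. The work is linear because the edges already removed pay for ever larger searches.

In the LOCAL model of distributed computing, Ghaffari \& Grunau \cite{gg} recently accelerated the halving method, and Brandt, Latypov \& Schneider \cite{bls} found a maximal matching deterministically in $\tilde O(\log n)$ rounds. These bounds do not carry over to the PRAM. In one LOCAL round a vertex may inspect all of its neighbors and perform unlimited computation, and \cite{bls} constructs its tables by exhaustive search.

\subsection{Model of computation}
We use the EREW PRAM with words of $O(\log n)$ bits. The \emph{work} of an algorithm is its total number of operations. The letter $n$ always refers to the input graph, which is simple, and we assume that $n$ is large. We write $\tilde O(t)$ for $t (\log \log n)^{O(1)}$.

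A multigraph is stored as an array of \emph{slots}. Each vertex owns a contiguous block of slots, and each edge occupies one slot at each endpoint, with pointers between the two. Slots may be empty. The \emph{width} is the greatest length of a block. The input is given in this form with $O(m+n)$ slots; this includes the adjacency arrays with cross pointers which are customary for linear-work algorithms \cite{gj}. At the end each vertex must know its partner, if it has one. For a star whose slots may be empty, this amounts to computing an OR, so $\Omega(\log n)$ time is necessary \cite{cdr}.

Most of our subroutines run in much less than $\log n$ time, so they cannot count or compact globally. We measure them as follows.

\begin{definition}
A procedure has \emph{local complexity} $(t,s)$ if it runs in time $t$, uses at most $2^s$ processors and memory cells for each slot of its input, and uses a random seed of at most $s$ bits, of which every processor holds a copy. We call $s$ the \emph{overhead}. A procedure has \emph{cost} $\tilde O(k)$ if it has local complexity $(\tilde O(k), \tilde O(k))$.
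\end{definition}

Both parameters add when procedures are composed or nested. We use the following operations freely. Replacing every slot by $2^s$ slots has local complexity $(O(s), O(s))$. Prefix sums, broadcasting and sorting \cite{cole} within blocks of length $D$ take $O(\log D)$ time. Arithmetic on numbers of $\polylog n$ bits has cost $\tilde O(1)$. With these we can split vertices, add parallel or pendant edges, and reduce the width to $D$ once all degrees are at most $D$. The total overhead will never exceed $\log n$. Thus addresses have $O(\log n)$ bits, and they serve as names for the vertices and edges of auxiliary graphs.

\subsection{Notation}
Logarithms are to base two. We set $L = \lceil \log n \rceil$ and $\lambda = \lceil \log L \rceil$. The letter $k$ denotes an integer with $\lambda^2 \leq k \leq O(\log n)$; in particular $\polylog n = 2^{o(k)}$. We write $A \lesssim B$ if $A \leq B \polylog n$. Parallel edges are counted with multiplicity. For a vector $x$ indexed by edges, we write $x(v) = \sum_{e \ni v} x_e$ and $|x| = \sum_e x_e$. A matching \emph{touches} an edge if it covers at least one of its endpoints.

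\section{Halving}
\label{halving-sec}
This section puts some standard arguments into the form that we need. In the first two lemmas, the width is at most the stated bound on the degree.

\begin{lemma}
\label{path-lemma}
Let $0 < \epsilon \leq 1/2$. In a bipartite multigraph with $m$ edges and maximum degree two, a matching of size at least $(1-\epsilon) m/2$ can be found deterministically with local complexity $(\tilde O(\log (1/\epsilon)), O(1))$.
\end{lemma}
\begin{proof}
We divide each path and cycle into segments, starting from single edges. In one round, we find a maximal set of disjoint pairs of adjacent segments by deterministic coin tossing \cite{cv}, in $O(\log^* n)$ time. We merge each pair, and attach each unpaired segment to a neighboring pair. After $t = \lceil \log (1/\epsilon) \rceil$ rounds, every segment has at most $4^t$ edges, and it has at least $2^t$ edges unless it is a whole component. Delete one edge at each boundary between segments; this removes at most $\epsilon m$ edges. Rank the remaining paths and even cycles by pointer jumping, and take alternate edges.
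\end{proof}

\begin{lemma}
\label{halve-lemma}
Let $0 < \epsilon \leq 1/2$ and $a = O(\log n)$. In a bipartite multigraph with $m$ edges and maximum degree at most $2^a$, a matching of size at least $(1-\epsilon) m/2^a$ can be found deterministically with local complexity $(\tilde O(a \log (1/\epsilon)), O(1))$.
\end{lemma}
\begin{proof}
For $i = 1, \dots, a$, divide each block into consecutive groups of $2^i$ slots. Inductively, each group holds at most two surviving edges. Regard the groups as vertices, apply Lemma~\ref{path-lemma} with error $\epsilon/a$, and keep only the matched edges. Each group records its surviving edge in its first slot, so the next step can be set up in constant time.
\end{proof}

\begin{proposition}
\label{const-prop}
In a graph with $m$ edges and width $\Delta \geq 2$, a matching which touches $\Omega(m)$ edges in expectation can be found with local complexity $(\tilde O(\log \Delta), \tilde O(1))$. If the graph has $O(m)$ slots, then a matching which touches $\Omega(m)$ edges can be found deterministically in $\tilde O(\log n)$ time and $O(m) + \polylog n$ work.
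\end{proposition}
\begin{proof}
Orient each edge toward its endpoint of higher degree, breaking ties by name. Let class $j$ consist of the $m_j$ edges whose head has degree in $(2^{j-1}, 2^j]$. Within a class, split each vertex into an in-copy and an out-copy, and apply Lemma~\ref{halve-lemma} with $\epsilon = 1/2$. The selected edges form disjoint directed paths in the original graph. From these, Lemma~\ref{path-lemma} extracts a matching $M_j$ with $|M_j| \geq m_j/2^{j+3}$.

Give each edge of $M_j$ the weight $2^j$. Choose a random residue modulo $4$ and retain the $M_j$ with $j$ in that residue class; their expected total weight is at least $m/32$. Drop each retained edge which meets a retained edge of a higher class. An edge causes at most two drops in each lower class, so at most $2/15$ of the weight is lost. The result is a matching. An edge of weight $2^j$ has an endpoint of degree more than $2^{j-1}$, so the number of touched edges is at least a quarter of the remaining weight.

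For the second claim we try all four residues. Sorting the edges into $O(\log n)$ classes takes linear work and $O(\log n)$ time \cite{cv}. A maximum matching in a graph of maximum degree two can be found within the same bounds, by optimal list ranking \cite{am}. We use this for the final extraction and for the first $2 \lambda$ halving steps. After the $i^{\text{th}}$ such step, we keep only $\lceil m_j/2^i \rceil$ edges of class $j$ and compact the array. The classes which are still unfinished then have $O(m/L^2 + L)$ edges in all, and Lemma~\ref{halve-lemma} finishes them within the stated work.
\end{proof}

\section{Bipartite graphs of small degree}
\label{small-sec}
In this section, all degrees and widths are at most $\polylog n$, and all procedures are deterministic.

\subsection{Squaring the error}
Lemma~\ref{halve-lemma} gives a nearly perfect matching in a regular graph whose degree is a power of two. For other degrees $p$, we follow Alon \cite{alon} in writing $2^a = \alpha p + \beta$ and combining $\alpha$ copies of the graph with $\beta$ copies of an approximate solution. The approximate solution may have negative entries, and this allows us to build it from two solutions of lower accuracy. The resulting schedule resembles the growth control of Johnson \& Metaxas \cite{jm}.

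\begin{theorem}
\label{regular-thm}
Let $2 \leq p \leq \polylog n$. Given a bipartite multigraph with $N$ vertices and maximum degree at most $p$, we can find at cost $\tilde O(k)$ a matching which misses at most $2^{-k} N$ of the vertices of degree $p$.
\end{theorem}
\begin{proof}
We construct procedures $\mathcal R_j$ which miss at most $\delta_j N$ vertices of any $p$-regular bipartite multigraph, where $\delta_j = 2^{-2^j}$. If a graph is not regular, we take two copies of it and join the two copies of each vertex $v$ by $p - \deg(v)$ edges. This is bipartite and $p$-regular. So $\mathcal R_j$ also applies to a graph of maximum degree at most $p$, and then it misses at most $2 \delta_j N$ vertices of degree $p$.

Let $a$ be minimal with $2^a \geq 2 p^3$, and write $2^a = \alpha p + \beta$ with $0 \leq \beta < p$. Then $\alpha \geq p^2$ and $\beta/2^a \leq 1/4$. Suppose that $z$ is an integer vector on the edges of a $p$-regular graph with all $z_e \geq -p$, such that $z(v) = 0$ for $h$ vertices and $z(v) = 1$ for the others. Take $\alpha + \beta z_e \geq 0$ copies of each edge $e$. This multigraph has maximum degree at most $2^a$ and has $(2^a N - \beta h)/2$ edges. By Lemma~\ref{halve-lemma}, at cost $\tilde O(\log (1/\epsilon))$ we get a matching in which the number of missed vertices is at most
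\begin{equation}
\label{fix-eqn}
h/4 + \epsilon N.
\end{equation}
For $\mathcal R_0$, we take $z = 0$ and $\epsilon = 1/4$.

To define $\mathcal R_{j+1}$, let $\delta = \delta_j$. First run $\mathcal R_j$ to get a matching $M$, and call the missed vertices \emph{holes}. For each edge $uv \in M$, pair the other $p-1$ edges at $u$ with the other $p-1$ edges at $v$. This partitions the edges outside $M$ among alternating walks, each of which is closed or joins two holes on opposite sides. Each hole is an end of $p$ walks, and each edge of $M$ is traversed $p-1$ times in all.

Call a walk \emph{long} if it has more than $p/\delta^2$ edges outside $M$. There are at most $\delta^2 N/2$ long walks. Using $O(\log (p/\delta))$ rounds of pointer jumping, form the multigraph on the holes which has one edge for each walk between holes that is not long. At most $\delta^2 N$ holes have degree below $p$ in it. Run $\mathcal R_j$ on this multigraph. The resulting matching misses at most $\delta^2 N + 2 \delta \cdot \delta N = 3 \delta^2 N$ holes.

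Start with the indicator vector of $M$, and add $+1, -1, \dots, +1$ along each selected walk. The resulting vector $z$ has $z_e \geq -p$. It has $z(v) = 1$ except at the missed holes, where $z(v) = 0$. With $\epsilon = \delta^2/4$, the bound (\ref{fix-eqn}) is at most $\delta^2 N$, as required.

The time and the overhead both satisfy $T_{j+1} \leq 2 T_j + \tilde O(2^j)$ with $T_0 = \tilde O(1)$. For $j = \lceil \log (k+1) \rceil$, this gives $T_j = \tilde O(k \log k) = \tilde O(k)$.
\end{proof}

\subsection{Rounding large entries}
We next allow weights of high precision, provided that none of them is very small. Let $q$ be the product of the primes up to $L^2$. Then $q = 2^{\Theta(L^2)}$.

\begin{proposition}
\label{crt-prop}
Consider a bipartite multigraph of maximum degree $D \leq \polylog n$, with a vertex set $S$ such that each vertex outside $S$ is a leaf attached to $S$. Let $y$ assign to each edge a multiple of $1/q$ in $[1/(2D), 1/2]$, such that $y(v) = 1$ for all $v \in S$. Then we can find at cost $\tilde O(k)$ a matching which misses at most $2^{-k} |S|$ vertices of $S$. The same holds if $D$ is only an upper bound on the degree.
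\end{proposition}
\begin{proof}
Let $A = 2 D L^4$ and $f = A y$. For each prime $p \mid q$, let $c_p$ be the inverse of $q/p$ modulo $p$, and let $f^p_e$ be the fractional part of $c_p (q/p) f_e$. Then $p f^p_e \in \{0, \dots, p-1\}$, and $f^p(v)$ is an integer for each $v \in S$. Since $\sum_p c_p q/p \equiv 1 \pmod q$, the vector $f - \sum_p f^p$ is integral.

We process all the primes in parallel. Take $p f^p_e$ copies of each edge $e$, and split each $v \in S$ into $f^p(v)$ vertices of degree exactly $p$. This multigraph has maximum degree at most $p$ and at most $2 D |S|$ vertices. Apply Theorem~\ref{regular-thm} with parameter $2k$, and let $g^p_e$ be the number of selected copies of $e$. Then $|g^p_e - f^p_e| \leq p$. For $v \in S$ we have $g^p(v) \leq f^p(v)$, with equality for all but $2^{-2k} \cdot 2 D |S|$ vertices.

The vector $g = f + \sum_p (g^p - f^p)$ is integral, and $|g_e - f_e| \leq L^4$. Hence $0 \leq g_e \leq A$. Also $g(v) \leq A$ for all $v \in S$, and the number of $v \in S$ with $g(v) < A$ is $\lesssim 2^{-2k} |S|$. Take $g_e$ copies of each edge $e$, and apply Theorem~\ref{regular-thm} once more, with degree bound $A$ and parameter $2k$. In all, $\lesssim 2^{-2k} |S|$ vertices of $S$ are missed.
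\end{proof}

\section{Graphs of large degree}
\label{large-sec}
In this section we prove our main rounding result. The graph need not be bipartite.

\begin{theorem}
\label{round-thm}
Let $\Lambda \leq 2^{O(k)}$ be a power of two. Let $H$ be a multigraph of width at most $\Lambda$ with $\nu \Lambda$ edges, in which any two vertices are joined by at most $2^{-110 k} \Lambda$ edges. Call a vertex \emph{full} if its degree is at least $(1 - 2^{-2k}) \Lambda$. There is a randomized procedure of cost $\tilde O(k)$ which finds a matching of $H$ missing at most $2^{-k} \nu$ full vertices in expectation.
\end{theorem}

We may assume that $H$ has an edge, so that $\Lambda \geq 2^{110 k}$. We fix the parameters
$$
\epsilon = 2^{-2k}, \qquad \ell = 48 k, \qquad \Lambda_1 = \Lambda/2^{\ell}, \qquad \Lambda_2 = (1+\epsilon) \Lambda_1, \qquad \delta = \Lambda^{-10}, \qquad \gamma = L^{-4}.
$$
Note that $\Lambda_2$ is an integer, and that there are at most $3 \nu$ full vertices.

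\subsection{Sampling with short seeds}
We use the small-bias spaces of \cite{nn, aghp}. For any $\delta' = 2^{-O(k)}$, a seed of $O(k)$ bits determines $n^{O(1)}$ bits such that every nonempty parity of at most $L^2$ of them has bias at most $\delta'$. Each bit can be computed from its index at cost $\tilde O(1)$. By Fourier expansion, an event defined by linear equations in at most $L^2$ of these bits has probability within $\delta'$ of its probability under independent bits.

The next lemma uses the gradually increasing independence of Celis, Reingold, Segev \& Wieder \cite{crsw}.

\begin{lemma}
\label{sample-lemma}
There is a number $\pi$ with $R := \pi \Lambda_2 \in [L^{20}, 2 L^{20})$, and a procedure of cost $\tilde O(k)$ which selects a random set of names, with the following properties.
\begin{enumerate}
\item Any one name is selected with probability $\pi \pm \delta$, and any two distinct names are both selected with probability $\pi^2 \pm \delta$.
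\item From any fixed set of $\Lambda_2$ names, the number selected is $(1 \pm \gamma) R$ with probability at least $1 - \delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu_0 = \Lambda_2$. While $\mu_t \geq 2 L^{20}$, let $\mu_{t+1} = \mu_t/2^{r_t}$, where $r_t$ is the largest integer for which this is at least $\max(\sqrt{\mu_t}, L^{20})$. After $O(\lambda)$ stages the sequence ends at a value $R$. In stage $t$, each name receives $r_t$ bits from a fresh space of bias $\delta'$, and it survives if they are all zero. Property (1) holds once $\delta' \leq \delta^2$.

For (2), write $\mu = \mu_{t+1}$. Suppose that between $\mu_t/2$ and $2 \mu_t$ names of the set enter stage $t$. Let $Y$ be the number which survive, and let $\bar Y \leq 2 \mu$ be its mean under independent bits. Let $w$ be the least even integer with $\mu^{w/8} \geq \delta^{-2}$. Then $w \log \mu = O(k)$, and so $w r_t \leq L^2$ and $3 w \leq \mu^{1/4}$. Under independent bits, we have the moment bound $\bE[(Y - \bar Y)^w] \leq 8 (w \bar Y + w^2)^{w/2}$ of Bellare \& Rompel \cite{br}. Expanding into monomials shows that the bias changes this moment by at most $\delta' (4 \mu^2)^w$. This is at most $1$ for a suitable $\delta' = 2^{-O(k)}$. Therefore
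$$
\Pr \bigl( |Y - \bar Y| > \mu^{3/4} \bigr) \leq 9 (3 w \mu)^{w/2} \mu^{-3w/4} \leq 9 \mu^{-w/8} \leq 9 \delta^2.
$$
Outside these events, each stage contributes a relative error $O(L^{-5})$. Summing over the $O(\lambda)$ stages gives (2).
\end{proof}

\subsection{Mapping to the hypercube}
Call a vertex of $H$ \emph{inner} if its degree is at least $\epsilon \Lambda$, and \emph{light} otherwise. The number $N$ of inner vertices is at most $2 \nu/\epsilon$.

Give each vertex $v$ a label $h(v) \in \{0,1\}^{\ell}$ from a space of bias $\delta$. An edge has \emph{type} $i$ if the labels of its endpoints differ in coordinate $i$ and nowhere else. Call $v$ \emph{irregular} if, for some $i$, its number of edges of type $i$ differs from $\deg(v)/2^{\ell}$ by more than $\epsilon \Lambda_1$.

We form a multigraph $H'$ as follows. Its \emph{real} edges are those edges of $H$ which have a type, have an inner endpoint, and have no irregular endpoint. Each vertex has at most $\Lambda_2$ real edges of each type. We then add \emph{dummy} edges, each with a type and each ending at a new leaf, until every inner vertex has exactly $\Lambda_2$ edges of each type.

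\begin{lemma}
\label{label-lemma}
The expected number of dummy edges at full vertices is $\lesssim \epsilon \nu \Lambda_1$. The expected number of pairs of real edges which share a light vertex is $\lesssim \epsilon \nu \Lambda_1^2$.
\end{lemma}
\begin{proof}
Let $\theta = 2^{-110 k}$, and let $X$ be the number of edges of type $i$ at $v$. Under independent labels, $X$ has mean $\deg(v)/2^{\ell}$ and variance at most $\theta \Lambda \deg(v)/2^{\ell} = \theta \Lambda_1 \deg(v)$. The bias adds $O(\delta \deg(v)^2)$ to the second moment about this mean, which at most doubles the bound. By Chebyshev's inequality, the expected number of irregular vertices is at most
$$
\sum_v \frac{2 \ell \theta \Lambda_1 \deg(v)}{(\epsilon \Lambda_1)^2} = \frac{4 \ell \theta 2^{\ell} \nu}{\epsilon^2}.
$$
An irregular vertex accounts for at most $2 \Lambda = 2^{\ell+1} \Lambda_1$ dummy edges, at itself and at its neighbors. Since $\theta 4^{\ell}/\epsilon^2 = 2^{-10k}$, the expected number of these is at most $\epsilon \nu \Lambda_1$. Apart from them, a full vertex needs at most $3 \epsilon \Lambda_1$ dummy edges of each type. This proves the first claim.

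A light vertex has at most $2 \epsilon \ell \Lambda_1$ real edges, and the expected total number of real edges is at most $2 \ell \nu \Lambda_1$. This proves the second claim.
\end{proof}

\subsection{Correcting the degrees}
Fix the labels and $H'$. Draw two independent samples $E_1, E_2$ of the edges of $H'$ using Lemma~\ref{sample-lemma}, and let $F$ be their disjoint union. For $j = 1,2$, let $U_j$ be the set of inner vertices which have $(1 \pm \gamma) R$ edges of every type in $E_j$. Call the vertices of $U_1 \cap U_2$ \emph{good}. An inner vertex fails to be good with probability at most $2 \ell \delta$.

We will perturb the unit weights on $E_2$ so as to cancel the degree errors of $E_1$, and vice versa. Let $s(v) = (-1)^{|h(v)|}$, where $|h(v)|$ is the Hamming weight. Adjacent inner vertices have opposite signs $s$. For $v \in U_2$, define
$$
b(v) = \begin{cases} s(v) \bigl( \deg_{E_1}(v) - \ell R \bigr) & \text{if $v \in U_1$,} \\ 0 & \text{otherwise.} \end{cases}
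$$
Thus $|b(v)| \leq \gamma \ell R$. We extend functions on $U_2$ by zero to all other vertices, and define an operator $P$ on such functions by
$$
(P \phi)(v) = \phi(v) + \frac{1}{2 \ell R} \sum_{vw \in E_2} \bigl( \phi(w) - \phi(v) \bigr) \qquad \text{for $v \in U_2$.}
$$
Its entries are nonnegative and its row sums are at most one. It describes a lazy random walk on $E_2$ which is killed when it leaves $U_2$. Note that $P$ does not depend on $E_1$. Let $t = 5 \ell$.

\begin{lemma}
\label{spread-lemma}
Every entry of $P^t$ is at most $41 \cdot 2^{-\ell/4} = 41 \epsilon^6$.
\end{lemma}
\begin{proof}
Fix $u \in U_2$. For $v \in U_2$, let $d(v)$ be the Hamming distance between $h(v)$ and $h(u)$, and let $\psi(v) = 2^{-d(v)}$. Consider an edge $vw \in E_2$ of type $i$. If $h(v)$ and $h(u)$ differ in coordinate $i$ then $\psi(w) \leq 2 \psi(v)$, and otherwise $\psi(w) \leq \psi(v)/2$. Hence for $d(v) \leq \ell/4$ we have
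$$
\frac{(P \psi)(v)}{\psi(v)} \leq 1 + \frac{(1+\gamma) d(v)}{2 \ell} - \frac{(1-\gamma)(\ell - d(v))}{4 \ell} \leq \frac{19}{20}.
$$
For $d(v) > \ell/4$ we have $(P \psi)(v) \leq 2 \psi(v) \leq 2 \cdot 2^{-\ell/4}$. So $P \psi \leq \frac{19}{20} \psi + 2 \cdot 2^{-\ell/4}$ everywhere. Iterating this inequality gives
$$
P^t(v,u) \leq (P^t \psi)(v) \leq (19/20)^{5 \ell} + 40 \cdot 2^{-\ell/4} \leq 41 \cdot 2^{-\ell/4}. \qedhere
$$
\end{proof}

\begin{lemma}
\label{correct-lemma}
At cost $\tilde O(k)$ we can compute weights $w_e = 1 \pm o(1)$ on $F$ such that
$$
\bE \Bigl[ \sum_{v \text{ good}} |w(v) - 2 \ell R| \Bigr] \lesssim \epsilon^3 N.
$$
\end{lemma}
\begin{proof}
Define
$$
\phi = \frac{1}{2 \ell R} \sum_{i=0}^{t-1} P^i b, \qquad \qquad w_e = 1 - \sum_{v \in e \cap U_2} s(v) \phi(v) \quad \text{for $e \in E_2$.}
$$
Define the weights on $E_1$ in the same way, with the roles of the samples exchanged. We have $|\phi(v)| \leq t \gamma/2$, so $w_e = 1 \pm o(1)$. The vertices of $U_2$ have polylogarithmic degree in $E_2$, and all the numbers involved are rationals of $\polylog n$ bits. So each of the $t$ applications of $P$ has cost $\tilde O(1)$.

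For a good vertex $v$, the alternation of the signs gives
$$
\sum_{e \in E_2 : v \in e} (w_e - 1) = - 2 \ell R \, s(v) \, (\phi - P \phi)(v) = - \bigl( \deg_{E_1}(v) - \ell R \bigr) + s(v) (P^t b)(v).
$$
Adding the corresponding identity for $E_1$, we see that $w(v) - 2 \ell R$ is the sum of $s(v) (P^t b)(v)$ and the analogous term with the samples exchanged. It therefore suffices to show that $\bE[ |(P^t b)(v)| ] \lesssim \epsilon^3$ for each fixed $E_2$ and each $v \in U_2$.

Let $\xi_e$ be the indicator that $e \in E_1$, and let $b'(u) = s(u) \sum_{e \ni u} (\xi_e - \pi)$ for $u \in U_2$, where the sum is over the $\ell \Lambda_2$ edges of $H'$ at $u$. Then $b'(u) = b(u)$ unless $u \notin U_1$, so $\bE[|b'(u) - b(u)|] \leq \ell \delta \Lambda \leq \epsilon^3$. We may thus replace $b$ by $b'$. Now
$$
(P^t b')(v) = \sum_e a_e (\xi_e - \pi), \qquad \text{where } a_e = \sum_{u \in e \cap U_2} s(u) P^t(v,u).
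$$
We have $\sum_e |a_e| \leq \ell \Lambda_2$. By Lemma~\ref{spread-lemma}, we also have $\sum_e a_e^2 \leq 2 \ell \Lambda_2 \sum_u P^t(v,u)^2 \leq 82 \ell \Lambda_2 \epsilon^6$. So Lemma~\ref{sample-lemma}(1) gives
$$
\bE \bigl[ (P^t b')(v)^2 \bigr] \leq \pi \sum_e a_e^2 + O(\delta) \Bigl( \sum_e |a_e| \Bigr)^2 \lesssim \epsilon^6. \qedhere
$$
\end{proof}

\subsection{Completing the matching}
\begin{proof}[Proof of Theorem~\ref{round-thm}]
Construct $H'$, $F$ and $w$ as above. For $e \in F$, let $y_e$ be $w_e/(2 \ell R)$ rounded down to a multiple of $1/q$. Let $Z = \sum_{v \text{ good}} |1 - y(v)|$. By Lemma~\ref{correct-lemma}, we have $\bE[Z] \lesssim \epsilon^3 N$.

\textbf{Making the sums exact.} Each good vertex $v$ with $h(v) \neq 0$ chooses a coordinate $i$ with $h(v)_i = 1$, and an incident edge $e_v \in F$ of type $i$. If the other end of $e_v$ is inner, then its label has smaller Hamming weight. We process these vertices in $\ell$ rounds, in decreasing order of Hamming weight. When $v$ is processed, we add the current value of $1 - y(v)$ to $y_{e_v}$. After that, $y(v) = 1$ and no edge at $v$ changes again. Each initial error is passed along at most $\ell$ edges, so the changes have total absolute value at most $\ell Z$.

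Call an edge \emph{spoiled} if it changed by more than $1/(8 \ell R)$. There are at most $8 \ell^2 R Z$ spoiled edges. Let $S$ be the set of good vertices which have a nonzero label and no spoiled edge. A given vertex has the zero label with probability at most $2^{-\ell} + \delta$. So the expected number of inner vertices outside $S$ is $\lesssim \epsilon^3 N$. The same bound holds for the number of edges of $F$ at these vertices. Indeed, a good vertex has at most $3 \ell R$ such edges, and an inner vertex always has at most $2 \Lambda$ of them and is good with probability at least $1 - 2 \ell \delta$.

\textbf{Rounding.} Keep the edges of $F$ with an end in $S$, and replace each end outside $S$ by a new leaf. This multigraph is bipartite, as the signs $s$ show. Its degrees are at most $3 \ell R$, its weights lie in $[1/(4 \ell R), 1/2]$, and $y(v) = 1$ on $S$. Proposition~\ref{crt-prop} with parameter $6k$ gives a matching which misses at most $\epsilon^3 N$ vertices of $S$. From this matching we remove
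\begin{enumerate}
\item the dummy edges;
\item the edges with an end at an inner vertex outside $S$;
\item the edges which share a light vertex with a different sampled edge of $H'$.
\end{enumerate}
What remains is a matching of $H$.

\textbf{The missed vertices.} A full vertex is missed only if it is outside $S$, or is missed by Proposition~\ref{crt-prop}, or its edge was removed. The first two causes and the removals of kind (2) contribute $\lesssim \epsilon^3 N \leq 2 \epsilon^2 \nu$ in expectation. Given $H'$, an edge is sampled with probability $O(\pi)$, and two distinct edges are both sampled with probability $O(\pi^2)$. Since $\pi \Lambda_1 \leq R \lesssim 1$, Lemma~\ref{label-lemma} shows that the removals of kinds (1) and (3) contribute $\lesssim \epsilon \nu$. The total is $\lesssim 2^{-2k} \nu$, and hence at most $2^{-k} \nu$.

Each of the $\ell$ rounds above has cost $\tilde O(1)$, and each of the constantly many other steps has cost $\tilde O(k)$.
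\end{proof}

\section{Fractional matchings}
\label{frac-sec}
We now construct the multigraphs to which Theorem~\ref{round-thm} will be applied. All procedures in this section are deterministic.

\subsection{Nearly maximal fractional matchings}
Suppose each vertex $v$ of a multigraph $G$ has a capacity $b_v$, which is an integer power of two. A vector $x \geq 0$ on the edges is \emph{feasible} if $x(v) \leq b_v$ for all $v$. With unit capacities, this is a fractional matching. We measure how far $x$ is from being maximal by the bilinear potential
$$
\Phi_G(x) = \sum_{uv \in E(G)} \rho_u \rho_v, \qquad \text{where } \rho_v = 1 - x(v)/b_v.
$$

The following degree reduction is a variant of the replacement product \cite{rvw}. The important point is that \emph{every} solution in the new graph is nearly as good in the old one.

\begin{lemma}
\label{expander-lemma}
Let $G$ have width $\Delta$, and let $0 < \eta \leq 1/2$. For each non-isolated vertex $v$, let $d_v$ be an integer between $\deg(v)$ and the length of its block. There is a power of two $B = \eta^{-O(1)}$ and a multigraph $G'$ with capacities, of width $B^2$ and with $B^2 |E(G)|$ edges, such that any feasible $x'$ on $G'$ yields a feasible $x$ on $G$ with
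$$
\Phi_G(x) \leq \Phi_{G'}(x')/B^2 + 2 \eta \sum_v d_v, \qquad \qquad x_e \leq B b_v/d_v \quad \text{for $v \in e$.}
$$
Constructing $G'$ and recovering $x$ have local complexity $(\tilde O(\log (\Delta/\eta)), \tilde O(\log (1/\eta)))$.
\end{lemma}
\begin{proof}
Let $q_v$ be the power of four with $d_v \leq q_v < 4 d_v$. Replace $v$ by $q_v$ copies, each of capacity $b_v/q_v$. On the copies, take a $B$-regular multigraph whose nontrivial normalized eigenvalues are at most $\eta$ in absolute value. A power of the Margulis-Gabber-Galil graph will do \cite{hlw}, and an edge of it can be followed in $O(\log B)$ time. Let $\Gamma_v(i)$ be the multiset of neighbors of copy $i$. If $e$ is the $i^{\text{th}}$ edge at $u$ and the $j^{\text{th}}$ edge at $v$, we replace it by the $B^2$ edges between $\Gamma_u(i)$ and $\Gamma_v(j)$. Each copy has degree at most $B^2$.

Let $x_e$ be the sum of $x'$ over the edges which replace $e$. Then $x$ is feasible. Those edges meet at most $B$ copies of $v$, so $x_e \leq B b_v/q_v$. Let $\rho'$ be the residual fractions in $G'$. Then $\rho_v$ is the average of $\rho'$ over all copies of $v$. Let $\hat \rho_{v,i}$ be its average over $\Gamma_v(i)$. The eigenvalue bound gives $\sum_{i \leq q_v} (\hat \rho_{v,i} - \rho_v)^2 \leq \eta^2 q_v$, and so
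$$
\sum_{i \leq \deg(v)} |\hat \rho_{v,i} - \rho_v| \leq \eta \sqrt{d_v q_v} \leq 2 \eta d_v.
$$
The edges which replace $e$ contribute $B^2 \hat \rho_{u,i} \hat \rho_{v,j}$ to $\Phi_{G'}(x')$. The lemma follows by summing the inequality $\rho_u \rho_v \leq \hat \rho_{u,i} \hat \rho_{v,j} + |\hat \rho_{u,i} - \rho_u| + |\hat \rho_{v,j} - \rho_v|$ over all $e$.
\end{proof}

\begin{theorem}
\label{frac-thm}
Let $G$, $\Delta$ and $d_v$ be as in Lemma~\ref{expander-lemma}, with unit capacities. With local complexity $(\tilde O(k + \log \Delta), \tilde O(k))$ we can find a fractional matching $x$ such that $\Phi_G(x) \leq 2^{-k} \sum_v d_v$, and $x_e \leq 2^{O(k)}/d_v$ whenever $v \in e$. Its entries have $O(\log n)$ binary digits.
\end{theorem}
\begin{proof}
We first construct procedures $\mathcal F_j$ which achieve $\Phi \leq \delta_j m$ on any multigraph with $m$ edges and any capacities, where $\delta_0 = 1/4$ and $\delta_{j+1} = 2 \delta_j^2$. Thus $\delta_j = 2^{-1-2^j}$. Each procedure begins by applying Lemma~\ref{expander-lemma} with $d_v = \deg(v)$. This gives a multigraph $G'$ with $m'$ edges, and adds at most $4 \eta$ to the ratio $\Phi/m$.

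In $\mathcal F_0$ we take $\eta = 1/16$, so that $G'$ has constant degree. Color its edges properly with $O(1)$ colors in $O(\log^* n)$ time \cite{gps}. For each color in turn, raise each edge of that color until an endpoint reaches its capacity. This gives $\Phi_{G'} = 0$.

In $\mathcal F_{j+1}$, write $\delta = \delta_j$ and take $\eta = \delta^2/8$ and $Q = 4/\delta^2$. Run $\mathcal F_j$ on $G'$, and let $\rho$ be the residual fractions. Form $G''$ by replacing each vertex $v$ of $G'$ by $\lfloor Q \rho_v \rfloor$ copies of capacity $b_v/Q$, and each edge by a complete bipartite graph. Then $G''$ has at most $Q^2 \delta m'$ edges. Run $\mathcal F_j$ on $G''$, and add the two solutions to get a feasible vector on $G'$.

Let $a_v$ be $1/Q$ times the sum of the final residual fractions of the copies of $v$ in $G''$. The final residual fraction of $v$ lies between $a_v$ and $\min(1, a_v + 1/Q)$. Also $\sum_{uv \in E(G')} a_u a_v = \Phi_{G''}/Q^2 \leq \delta^2 m'$. Hence $\Phi_{G'} \leq (\delta^2 + 2/Q) m'$, and $\Phi/m \leq \delta^2 + 2/Q + 4 \eta = 2 \delta^2$.

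Both recursive calls are on graphs of width $2^{O(2^j)}$. On such graphs, the time and the overhead satisfy $T_{j+1} \leq 2 T_j + \tilde O(2^j)$, so that $T_j = \tilde O(k)$ for $j = \lceil \log k \rceil$.

To prove the theorem, apply Lemma~\ref{expander-lemma} with the given $d_v$ and with $\eta = 2^{-k-2}$, and run this $\mathcal F_j$ on the result. Along any branch of the recursion, the capacities are divided by powers of two whose product is at most $2^{O(k)} \Delta$. This gives the bound on the number of digits.
\end{proof}

\subsection{Reducing the denominators}
If $\Delta \leq 2^{O(k)}$, then truncating $x$ to $O(k)$ digits does no harm. For larger $\Delta$ it may destroy all of $x$, and halving one digit at a time would take $k \log \Delta$ time. This case will arise only $\tilde O(1)$ times, so we can afford to use global sorting. We adapt the block-by-block extraction of Nisan \& Zuckerman \cite{nz}, with sorting used to produce the blocks.

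\begin{lemma}
\label{extract-lemma}
Consider a $2^d$-regular bipartite multigraph with $N$ vertices on each side, where $d \geq 40 k$. With local complexity $(\tilde O(\log n), \tilde O(k))$ we can find a subgraph which has maximum degree at most $2^{40k}$ and at least $(1 - 2^{-k}) 2^{40k} N$ edges.
\end{lemma}
\begin{proof}
Let $\ell_0 = 20 k$, $a_t = \lfloor \ell_t/5 \rfloor$, $\ell_{t+1} = \ell_t + a_t$ and $d_t = 5 (\ell_t - \ell_0)$. For any bipartite multigraph and any $\sigma \in \{0,1\}^{\ell_0}$, we define edge labels $c_t(e, \sigma) \in \{0,1\}^{\ell_t}$ which begin with $\sigma$. They have the following property: if $\deg(v) \geq 2^{d_t}$, and $e \ni v$ and $\sigma$ are uniformly random, then $c_t(e, \sigma)$ is within total variation distance $2 t \cdot 2^{-2k}$ of uniform.

We start with $c_0(e, \sigma) = \sigma$. To define $c_{t+1}$, let $a = a_t \geq 4k$. Number the edges at each vertex consecutively. Let $Z(e) \in \{0,1\}^{4a}$ consist of the two numbers of $e$, each taken modulo $2^{2a}$. Split every vertex according to the value of $Z$, and compute $c_t$ in the resulting multigraph. The first $5a - 1$ bits of $c_t(e, \sigma)$ specify an $a \times 4a$ Toeplitz matrix over $GF(2)$. Append the product of this matrix with $Z(e)$ to obtain $c_{t+1}(e, \sigma)$.

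Suppose that $\deg(v) \geq 2^{d_{t+1}} = 2^{d_t + 5a}$. The vertex $v$ splits into at most $2^{4a}$ pieces, so at most a $2^{-a}$ fraction of its edges lie in pieces of degree below $2^{d_t}$. Hence $(Z, c_t)$ is within distance $2 t \cdot 2^{-2k} + 2^{-a}$ of $Z$ paired with an independent uniform string. No value of $Z$ has probability above $2^{1-2a}$, and Toeplitz matrices form a universal hash family. By the leftover hash lemma \cite{ill}, the $a$ new bits add at most $\frac{1}{2} \sqrt{2^a \cdot 2^{1-2a}} \leq 2^{-2k}$ to the distance. This proves the property for $t+1$.

Now take the largest $t$ with $d_t \leq d$. Then $t = O(\lambda)$. Also $d < d_t + \ell_t = 6 (\ell_t - \ell_0) + 20k$, so $\ell_t - \ell_0 \geq d/12$. Let $r = \min(\lfloor d/12 \rfloor, d - 40 k)$, and color each edge with the $r$ bits of its label which follow $\sigma$. Delete edges so that no vertex has more than $2^{d-r}$ edges of one color. On average over $\sigma$, this removes an $O(\lambda 2^{-2k})$ fraction of the edges. We try all $\sigma$ in parallel, and take the seed and color which retain the most edges of the original graph. We then add dummy edges to make this color class $2^{d-r}$-regular.

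After $O(\lambda)$ repetitions we reach $d = 40k$, and we discard the dummy edges. Each repetition increases the fraction of dummy edges by $O(\lambda 2^{-2k})$, so the final fraction is below $2^{-k}$. In all, we use $O(\lambda^2)$ rounds of sorting and counting.
\end{proof}

\begin{proposition}
\label{discrete-prop}
Let $x$ be a fractional matching whose entries have $O(\log n)$ binary digits, and let $\Lambda$ be a power of two with $2^{42 k} \leq \Lambda \leq 2^{O(k)}$. With local complexity $(\tilde O(\log n), \tilde O(k))$ we can find a multigraph $H$ of maximum degree at most $\Lambda$, consisting of at most $\Lambda x_e + O(\log n)$ copies of each edge $e$, such that
$$
\sum_{v: x(v) \geq 1/2} \max \bigl( 0, x(v) - \deg_H(v)/\Lambda \bigr) \leq O(2^{-k} |x|).
$$
\end{proposition}
\begin{proof}
Let $f = (1 - 2^{-k}) \Lambda x$. Put $\lfloor f_e \rfloor$ copies of each edge $e$ into $H$. For $r \geq 1$, let $E_r$ be the set of edges for which $f_e$ has a one in the binary place $2^{-r}$. We process the $O(\log n)$ sets $E_r$ in parallel.

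Let $d = r + 40 k$. Discard fewer than $2^d$ edges of $E_r$, so that the number left is a multiple of $2^d$, and orient the rest arbitrarily. List them once in order of their tails and once in order of their heads, and cut both lists into chunks of $2^d$ edges. With the chunks as vertices, we have a $2^d$-regular bipartite multigraph. Apply Lemma~\ref{extract-lemma}, and put one copy of each selected edge into $H$.

A chunk stands for weight $2^{d-r} = 2^{40k}$, and it receives at most that many selected edges. Call the difference its \emph{shortfall}. The total shortfall over all $r$ is at most $2^{1-k} \sum_r 2^{-r} |E_r| \leq 2^{1-k} \Lambda |x|$. For each $r$, the remaining edges at $v$ fill some chunks which belong to $v$ alone, and meet at most four other chunks. The discarded edges have weight less than $2^{40k}$. So, up to an error $O(2^{40k} \log n) \leq 2^{-k} \Lambda$, the degree of $v$ in $H$ is $f(v)$ minus the shortfall of its own chunks. In particular it is at most $\Lambda$. The stated sum has at most $4 |x|$ terms, and the bound follows.
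\end{proof}

\section{Maximal matching}
\label{mm-sec}
We first combine the last two sections to remove the edges at vertices of high degree. All the graphs denoted $G$ in this section are simple.

\begin{proposition}
\label{band-prop}
There is a constant $a$ with the following property. Let $G$ have maximum degree at most $\Delta$, where $\Delta \geq 2^{ak}$ is a power of two. Let $W$ be a vertex cover of $G$ whose vertices have blocks of length at least $\Delta$. With local complexity $(\tilde O(\log n), \tilde O(k))$ we can find a matching which leaves at most $2^{-k} \Delta |W|$ edges untouched in expectation. If $G$ has width $2^{O(k)}$, then the cost is $\tilde O(k)$.
\end{proposition}
\begin{proof}
Apply Theorem~\ref{frac-thm} with parameter $12k$, taking $d_v = \Delta$ on $W$ and $d_v = \deg(v)$ elsewhere. Since $W$ is a vertex cover, we have
$$
\Phi_G(x) \leq 2^{1-12k} \Delta |W|, \qquad x_e \leq 2^{O(k)}/\Delta, \qquad |x| \leq |W|.
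$$
Call $v$ \emph{saturated} if $x(v) \geq 1 - 2^{-5k}$. At most $2^{1-2k} \Delta |W|$ edges have no saturated endpoint.

If $G$ has width $2^{O(k)}$, let $\Lambda = 2^{300k} \Delta$ and let $H$ have $\lfloor \Lambda x_e \rfloor$ copies of each edge $e$. Every saturated vertex then has degree at least $(1 - 2^{-4k}) \Lambda$ in $H$. In the general case, let $\Lambda = 2^{300k}$ and obtain $H$ from Proposition~\ref{discrete-prop} with parameter $7k$. The same degree bound then holds for all but $O(2^{-3k} |W|)$ saturated vertices.

In both cases $H$ has maximum degree at most $\Lambda$ and at most $\Lambda |W|$ edges. If $a$ is large enough, its multiplicities are at most $2^{-220k} \Lambda$. So Theorem~\ref{round-thm} applies with parameter $2k$. Its matching misses $O(2^{-2k} |W|)$ saturated vertices in expectation, and each of these has at most $\Delta$ edges in $G$. Thus the expected number of untouched edges is $O(2^{-2k} \Delta |W|)$.
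\end{proof}

Let us call an edge \emph{$k$-heavy} if it has an endpoint of degree at least $2^{4ak}$.

\begin{proposition}
\label{heavy-prop}
Let $G$ have $m$ edges, all of them $k$-heavy. With local complexity $(\tilde O(\log n), \tilde O(k))$ we can find a matching which leaves at most $2^{-k} m$ edges untouched in expectation. If $G$ has width $2^{O(k)}$, then the cost is $\tilde O(k)$.
\end{proposition}
\begin{proof}
Let $\Delta_j = 2^{2kj}$, and let $W_j$ be the set of vertices with degree in $[\Delta_{j-1}, \Delta_j)$. Then $\sum_j \Delta_j |W_j| \leq 2^{2k+1} m$. Let $G_j$ consist of the edges whose endpoint of higher degree is in $W_j$. If $G_j$ is nonempty, then $\Delta_j \geq 2^{4ak}$. We store each $G_j$ in its own copy of the array of $G$, stretched by a factor $2^{2k}$.

For all even $j$ in parallel, apply Proposition~\ref{band-prop} to $G_j$ and $W_j$ with parameter $4k$, obtaining matchings $M_j$. These calls can share one seed, as we only add their expectations. Drop each edge of $M_j$ which meets an edge of some $M_i$ with $i > j$. The remaining edges form a matching. Remove the edges it touches, and then do the same for odd $j$.

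An edge of $G_j$ remains untouched only if $M_j$ did not touch it, or it meets a dropped edge of $M_j$. A dropped edge of $M_j$ meets at most $2 \Delta_j$ edges of $G_j$. Each of the at most $|W_i|$ edges of $M_i$ causes at most two drops in each $M_j$ with $j \leq i-2$, and $\sum_{j \leq i-2} \Delta_j \leq 2^{1-4k} \Delta_i$. So the expected number of untouched edges is at most
$$
(2^{-4k} + 8 \cdot 2^{-4k}) \sum_j \Delta_j |W_j| \leq 18 \cdot 2^{-2k} m \leq 2^{-k} m. \qedhere
$$
\end{proof}

\subsection{The SHRINK algorithm}
The next algorithm takes a parameter $K$ of the form $2^i \lambda^2$. Whenever it finds a matching, it adds that matching to its output and deletes the touched edges. Degrees refer to the current graph.

\begin{algorithm}[H]
\centering
\begin{algorithmic}[1]
\For{$k = K, K/2, K/4, \dots, \lambda^2$}
\State Repeat $2K/k$ times: apply Proposition~\ref{heavy-prop} to the subgraph of $k$-heavy edges.
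\State Set aside the edges which are still $k$-heavy, removing them from the current graph.
\EndFor
\State Apply the randomized procedure of Proposition~\ref{const-prop} $CK$ times, for a large constant $C$.
\end{algorithmic}
\caption{SHRINK($G,K$)}
\end{algorithm}

\begin{theorem}
\label{shrink-thm}
There is a constant $c$ with the following property. Let $K = 2^i \lambda^2$ satisfy $K \lambda^c \leq \log n$, and let $G$ have $m$ edges and $O(m)$ slots. There is a deterministic algorithm to find a matching of $G$ which leaves at most $2^{-K} m$ edges untouched, using $\tilde O(\log n)$ time and $O(2^{K \lambda^c} m)$ processors.
\end{theorem}
\begin{proof}
We first analyze SHRINK with a random seed. A $k$-heavy edge is also $k$-heavy within the subgraph of $k$-heavy edges, so Proposition~\ref{heavy-prop} applies in line 2. Degrees only decrease, so each application multiplies the expected number of $k$-heavy edges by at most $2^{-k}$. Hence each execution of line 3 sets aside at most $2^{-2K} m$ edges in expectation. Line 4 leaves at most $2^{-2K} m$ edges in expectation. In total, the expected number of untouched edges is $O(\lambda 2^{-2K} m) \leq 2^{-K} m$.

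For $k = K$ there are two applications of Proposition~\ref{heavy-prop}, and this iteration has local complexity $(\tilde O(\log n), \tilde O(K))$. When a later value of $k$ is reached, the preceding execution of line 3 has reduced all degrees below $2^{8ak}$. So the width can be taken to be $2^{O(k)}$, and the iteration has cost $(2K/k) \cdot \tilde O(k) = \tilde O(K)$. In line 4 the width is $2^{O(\lambda^2)}$, so each application has cost $\tilde O(1)$. There are $O(\lambda)$ values of $k$. Therefore SHRINK has local complexity $(\tilde O(\log n), K \lambda^c/2)$ for some constant $c$.

Now make one copy of $G$ for each seed, and distribute that seed to the processors of the copy. Run SHRINK on all the copies, count the untouched edges in each, and take the best. The copying and counting take $O(\log n)$ time.
\end{proof}

\subsection{Linear work}
\begin{proof}[Proof of Theorem~\ref{main-thm}]
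We repeatedly find a matching, add it to the output, and delete the edges it touches. At the start, and after each such step, we compact the array and discard isolated vertices. This takes $O(\log n)$ time and work linear in the current size. When no edges remain, the output is a maximal matching.

We begin with $O(\lambda^{c+3})$ applications of the deterministic algorithm of Proposition~\ref{const-prop}. The number of edges decreases geometrically, so they take $\tilde O(\log n)$ time and $O(m+n)$ work. They leave at most $2^{-P} m$ edges, where $P = \lambda^{c+3}$.

Suppose that at most $2^{-P} m$ edges remain, where $P \geq \lambda^{c+3}$. If any edge remains, then $P \leq \log m \leq 2 \log n$. Take the largest $K = 2^i \lambda^2$ with $K \lambda^c \leq P/2$, and apply Theorem~\ref{shrink-thm}. This takes $\tilde O(\log n)$ time, and its work is at most
$$
2^{P/2} \cdot 2^{-P} m \cdot \tilde O(\log n) \leq m/\log n.
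$$
We may then replace $P$ by $P + K \geq P \bigl( 1 + 1/(4 \lambda^c) \bigr)$. After $O(\lambda^{c+1})$ such steps we have $P > \log m$, and the graph is empty. These steps take $\tilde O(\log n)$ time and $O(m)$ work in all.
\end{proof}

\end{document}
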